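\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title{Special cycles above the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergeron, Li, Millson and M\oe glin proved that special cycles span the low degree cohomology of arithmetic manifolds of orthogonal type. For a congruence hyperbolic $p$-manifold their theorem covers the degrees $n<p/3$. We treat the degrees above the middle. For closed manifolds we prove that special cycles span $H^n$ when $n>(3p-2)/5$, and that this bound is optimal. For non-compact manifolds we prove the $L^2$ statement, residual spectrum included, when $n\geq 2p/3$. In signature $(p,q)$ with $q\geq 3$ odd, the positive dimensional special cycles above the middle degree are rationally null-homologous.
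\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Geodesic cycles in hyperbolic manifolds}
Totally geodesic submanifolds have been a basic source of homology classes in arithmetic hyperbolic manifolds since the work of Millson \cite{Mi} and Millson--Raghunathan \cite{MiR}. Let $F$ be a totally real field. Let $V$ be a quadratic space over $F$, of signature $(p,1)$ at one real place and positive definite at the others, with $p\geq 3$. A torsion free congruence subgroup $\Gamma$ of $\SO(V)$ contained in $\SO_0(p,1)$ defines a hyperbolic manifold $Y=\Gamma\backslash D$. A totally positive definite subspace $U\subset V$ of dimension $n$ defines an immersed totally geodesic submanifold $Z_U=\Gamma_U\backslash D_U$ of codimension $n$. Here $D_U$ is the hyperbolic space of $U^\perp$ and $\Gamma_U$ is the pointwise stabilizer of $U$. These are the \emph{special cycles}.

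For $n<p/3$ the special cycles span $H^n(Y,\QQ)$. This is due to Bergeron, Millson and M\oe glin \cite{BMM} when $Y$ is closed, and to the same authors with Li \cite{BLMM} when it is not. There is no Lefschetz operator on $Y$, so these theorems say nothing about the cycles of small dimension. For those we obtain a larger range.

\begin{theorem}\label{closed}
Suppose that $Y$ is closed and that $1\leq r<\frac{2(p+1)}{5}$. Then $H_r(Y,\QQ)$ is spanned by special cycles. Equivalently, special cycles span $H^n(Y,\QQ)$ for $\frac{3p-2}{5}<n<p$.
\end{theorem}

\begin{corollary}\label{cor}
If $Y$ is closed and $p\geq 5$, totally geodesic surfaces span $H_2(Y,\QQ)$. For $r$ as in Theorem \ref{closed} and $r\leq k<p$, every nonzero class in $H^r(Y,\QQ)$ has nonzero restriction to some totally geodesic $k$-dimensional submanifold.
\end{corollary}

Bergeron and Clozel \cite{BC} proved such a Lefschetz property in degrees up to half the dimension of the submanifold. One would like Theorem \ref{closed} to hold for all $r<p/2$. In fact it fails for every remaining $r$.

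\begin{theorem}\label{sharp}
Let $F\neq\QQ$ and $\frac{2(p+1)}{5}\leq r<\frac p2$. Assume that $V$ has Witt index at least $r$ at every finite place. Then, for some $\Gamma$, the special cycles do not span $H_r(Y,\QQ)$.
\end{theorem}

The assumption on $V$ is automatic if $p\geq 2r+2$. If $p=2r+1$ it says that $\SO(V)$ is quasi-split at the finite places, and such $V$ exist over every $F\neq \QQ$.

\subsection{General results for hyperbolic manifolds}
Now allow $Y$ to be non-compact. For $r<p/2$ a square integrable harmonic $r$-form is integrable over every $r$-dimensional special cycle (see \S\ref{cusps}). The cycle therefore has a Poincar\'e dual among the square integrable harmonic $(p-r)$-forms. Theorem \ref{closed} is a case of our main result.

\begin{theorem}\label{main}
Let $r\geq 1$ and $n=p-r$. Suppose that
\begin{equation}\label{range}
F\neq\QQ \text{ and } 5r<2(p+1),\qquad\text{or}\qquad F=\QQ\text{ and } 3r\leq p.
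\end{equation}
Then the space of square integrable harmonic $n$-forms on $Y$ is spanned by the Poincar\'e duals of special cycles.
\end{theorem}

In particular the images of these duals span the space $\bar H^n(Y,\CC)$ of \cite{BLMM}.

\begin{remark}
We do not prove that the bound for $F=\QQ$ is optimal. Theorem \ref{sharp} concerns special cycles. It makes no claim about the totally geodesic submanifolds that come from quadratic spaces over extensions of $F$.
\end{remark}

\subsection{Other signatures}
The main theorem of \cite{BLMM} is stated in signature $(p,q)$. For even $q$, multiplication by the Euler class carries it to the upper degrees. For odd $q$ the Euler class is zero, and hyperbolic manifolds turn out to be the only case in which special cycles contribute there.

\begin{theorem}\label{oddq}
Let $V$ have signature $(p,q)$ at one real place and be positive definite at the others, with $q\geq 3$ odd. If $p/2<n<p$, every special cycle of codimension $nq$ has zero class in $H^{nq}(Y,\QQ)$.
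\end{theorem}

\subsection{The method}
We follow \cite{BMM,BLMM} in combining Arthur's classification, the theta correspondence and the theory of Kudla--Millson \cite{KM}. In those papers a class of degree $r$ is lifted to $\Mp_{2r}$, which requires a pole of an $L$-function. We lift it to $\Mp_{2(p-r)}$. By Gan--Qiu--Takeda \cite{GQT} and Yamana \cite{Ya}, this only requires a nonzero value. Moreover we may twist by quadratic characters, subject to a sign condition at one real place. If $3r\leq p$ no central value intervenes. If $5r<2(p+1)$ at most one does, it belongs to $\GL_2$, and a second real place lets us correct its root number. Beyond this bound two central values can occur whose root numbers are opposite under every twist.

For $p=3$ our lift is essentially that of Harris--Soudry--Taylor \cite{HST}. Funke and Millson \cite{FM} studied the Kudla--Millson lift of forms that do not decay in the cusps of a hyperbolic manifold. Like \cite{BMM,BLMM}, Theorems \ref{closed}, \ref{sharp} and \ref{main} rest on \cite{Ar}, and hence on the stabilization of the twisted trace formula.

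\subsection{Outline}
In Section 3 we describe the relevant Arthur parameters and find a quadratic twist with a nonzero $L$-value. Section 4 contains the local theta correspondence. In Section 5 we prove that the global lift is nonzero, for cuspidal and for residual representations. Theorem \ref{main} is deduced in Section 6. Theorems \ref{sharp} and \ref{oddq} are proved in Section 7.

\section{Notations and conventions}

\subsection{Orthogonal groups}
Let $\AA$ be the adele ring of $F$ and $v_0$ the indefinite place. Put $G=\OO(V)$, $m=\dim V$ and $[G]=G(F)\backslash G(\AA)$. Except in Lemma \ref{components} and \S\ref{pfodd}, we assume $q=1$ and $1\leq r<p/2$. Note that \eqref{range} implies $r<p/2$. We put
$$n=p-r,\qquad a=p-2r,\qquad s_0=\tfrac{a+1}{2}=n+1-\tfrac m2 .$$

Let $\nu$ be the spinor norm, which sends the reflection in $x$ to $(x,x)$. A \emph{sign character} is an automorphic character $(\chi\circ\nu)\prod_{v\in T}\det_v$ of $G(\AA)$, where $\chi^2=1$ and $T$ is a finite set of places of even cardinality. Quadratic characters are allowed to be trivial. We fix a lattice in $V$. A finite place is \emph{good} if it is odd and the lattice is self-dual there; then $K_v$ denotes the stabilizer of the lattice.

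The \emph{lift to genus $k$} is the theta lift to $\Mp_{2k}$, with $G$ acting linearly on $\cS(V^k)$. We write
$$\theta(\phi,\varphi)(g)=\int_{[G]}\theta(g,h;\phi)\varphi(h)\,dh,\qquad \theta(g,h;\phi)=\sum_{x\in V^k}\omega(g,h)\phi(x).$$

\subsection{Harmonic forms}\label{harm}
Let $K_\infty$ be a maximal compact subgroup of $G(F\otimes\RR)$. For a small compact open subgroup $K\subset G(\AA_f)$, the space
$$X_K=G(F)\backslash G(\AA)/K_\infty^0K$$
is a finite union of manifolds $Y$, and every $Y$ is finitely covered by a component of some $X_K$. Sign characters are locally constant functions on these spaces. Let $\cH$ be the union over $K$ of the spaces of square integrable harmonic $r$-forms on $X_K$.

The group $\SO_0(p,1)$ has a unique irreducible unitary representation $A_r$ with cohomology in degree $r$ (see \cite[VI.4]{BW} and \cite{KS}). It is realized on the exact $r$-forms on the sphere $S^{p-1}\subset\RR^p$. It contains $\wedge^r\CC^p$ once, as the restrictions of the constant forms. It has four extensions to $\OO(p,1)$, permuted by twisting with $\det$ and $\sgn\circ\nu$. Let $A_r^\star$ be the extension in which $\wedge^r\CC^p$ becomes the representation $\wedge^n\CC^p\boxtimes 1$ of $\OO(p)\times\OO(1)$.

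An irreducible $\Pi\subset L^2([G])$ is \emph{of type $r$} if $\Pi_{v_0}$ extends $A_r$ and $\Pi_v\in\{1,\det\}$ at the other real places. It is \emph{normalized} if moreover $\Pi_{v_0}=A_r^\star$ and the other real components are trivial. By Matsushima's formula, $\cH$ is a semisimple $K_\infty\times G(\AA_f)$-module. Its irreducible submodules are the spaces $\cH[\Pi]$ of forms with coefficients in some $\Pi$ of type $r$. We index the coefficients of $\alpha$ by the $n$-element subsets $I\subset\{1,\dots,p\}$, writing $\omega_I\wedge\alpha=\varphi_I\,\mathrm{vol}$, where $\omega_1,\dots,\omega_p$ is the standard coframe.

\subsection{Cusps}\label{cusps}
If $V$ is isotropic then $F=\QQ$ and $V=\QQ e\oplus V_1\oplus\QQ e'$, with $e,e'$ isotropic, $(e,e')=-1$ and $V_1$ definite. Let $P$ be the stabilizer of $\QQ e$. Its Levi factor is $\GL_1\times \OO(V_1)$. We parametrize the hyperboloid $D$ by
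\begin{equation}\label{coord}
z=y^{-1}\bigl(e'+\zeta+\tfrac12((\zeta,\zeta)+y^2)e\bigr),\qquad \zeta\in V_1\otimes\RR,\ y>0 .
\end{equation}
Write the constant term of $\alpha\in\cH$ as $\alpha_0(y)+dy\wedge\alpha_1(y)$. It is closed and coclosed, so $\alpha_0$ is independent of $y$ and $\alpha_1$ is proportional to $y^{a}$. Square integrability forces $\alpha_1=0$, and also $\alpha_0=0$ if $a=1$. Thus
\begin{equation}\label{const}
\alpha=\alpha_0+\text{a rapidly decreasing form},
\end{equation}
where $\alpha_0$ is an $r$-form in $d\zeta$ with constant coefficients. An end of an $r$-dimensional special cycle has an $(r-1)$-dimensional cross-section, so $\alpha_0$ vanishes on it. Hence $\int_{Z_U}\alpha$ converges.

\section{Arthur parameters and quadratic twists}
In this section we recall what we need from Arthur's theory, and we locate the central values that occur at $s_0$.

\subsection{Global parameters}\label{arthur}
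Let $\pi$ be a discrete automorphic representation of $\SO(V)$ with the infinitesimal character of the trivial representation. It has a parameter $\psi=\boxplus_i\,\mu_i[b_i]$ (see \cite{Ar}, \cite[\S3]{BLMM}, \cite{CZ,Is}). Here $\mu_i$ is a self-dual cuspidal representation of $\GL_{d_i}$, the \emph{blocks} $\mu_i[b_i]$ are distinct, and $\sum d_ib_i=2[m/2]$. The representation $\mu_i$ is symplectic exactly when $b_i\not\equiv a \pmod 2$. Let $\chi$ be quadratic. If $S$ contains the ramified places of $\chi$ and a fixed finite set depending on $\pi$, then
\begin{equation}\label{Lfact}
L^S(s,\pi\otimes\chi\circ\nu)=\prod_i\ \prod_{j=(1-b_i)/2}^{(b_i-1)/2}L^S(s+j,\mu_i\chi).
\end{equation}
Parameters and $L$-functions for $G$ are defined by restriction to $\SO(V)$.

Let $\cS_\psi$ be the component group of $\psi$. For $s\in\cS_\psi$, let $\Theta_{\psi_v,s}$ be the transfer to $\SO(V_v)$ of Arthur's stable character on the endoscopic group attached to $s$. The stable trace formula and the stable multiplicity formula \cite[Theorem 4.1.2]{Ar} give, for every parameter $\psi$ of the above kind,
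\begin{equation}\label{trace}
\operatorname{tr}\bigl(f\mid L^2_{\mathrm{disc},\psi}\bigr)=\sum_{s\in\cS_\psi}c_s\prod_v\Theta_{\psi_v,s}(f_v),\qquad c_s\neq 0 ;
\end{equation}
compare \cite[\S4]{Ta}. For even $m$ the test functions are taken invariant under the outer automorphism. In particular $\pi_v$ occurs in one of the $\Theta_{\psi_v,s}$. Its Langlands exponents are bounded by those of $\psi_v$ (see \cite[\S3]{BLMM} and \cite[Appendix]{BMM}).

\subsection{Real places}\label{real}
Let $v$ be real, and let $\delta_t$ be the discrete series parameter of $\GL_2(\RR)$ with infinitesimal character $\pm t$. The infinitesimal character of $\psi_v$ forces
$$\psi_v=\bigoplus_j\delta_{t_j}[n_j]\oplus\psi_u,\qquad t_j\geq \tfrac{n_j-1}{2},$$
where $\psi_u$ is the parameter of a quadratic character of a special orthogonal group in $m-2k$ variables and $k=\sum n_j$. So $\psi_u$ is zero, $\epsilon[m-2k-1]$ or $\epsilon[m-2k-1]\oplus\epsilon'$, with $\epsilon,\epsilon'$ characters.

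The packet of $\psi_v$ is the Adams--Johnson packet. That is, $\Theta_{\psi_v,s}$ is a combination, with nonzero coefficients, of the representations cohomologically induced from characters of the Levi subgroups $\prod \mathrm U(p_j,q_j)\times\SO(p_0,q_0)$ with $p_j+q_j=n_j$. This is proved in \cite{AMR} for quasi-split groups and in \cite[Theorem 9.3]{MR1}, \cite{MR2} in general. In $\SO(p,1)$ only $\prod\mathrm U(n_j)\times\SO(p-2k,1)$ is possible, and it gives $A_k$. In $\SO(m)$ we get the trivial representation.

\begin{lemma}\label{blocks}
Let $\Pi$ be of type $r$, and call a block \emph{long} if $b_i>a$. If $3r\leq p$ there is no long block. If $5r<2(p+1)$ there is at most one, and it has $d_i=2$.
\end{lemma}
\begin{proof}
At $v_0$ we have $k=r$, so $m-2k-1=a$. Hence long blocks do not meet $\psi_u$. Their $d_i$ are therefore even, and $(a+1)\sum_{\rm long}d_i\leq 2r$. Finally $3r\leq p$ means $2r<2(a+1)$, and $5r<2(p+1)$ means $2r<4(a+1)$.
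\end{proof}

\subsection{Quadratic twists}
Let $\mu$ be a cuspidal representation of $\mathrm{PGL}_2$ and let $\chi$ be quadratic. If $S'$ contains the real places and the ramified places of $\mu$, the root number is
\begin{equation}\label{root}
\varepsilon(\mu\chi)=\prod_{v\in S'}\varepsilon(\mu_v\chi_v)\chi_v(-1).
\end{equation}
We use the following theorem of Waldspurger \cite{Wa} and Friedberg--Hoffstein \cite[Theorem B]{FH}. If $\varepsilon(\mu\chi_1)=1$ for a quadratic $\chi_1$, then $L(\frac12,\mu\chi)\neq0$ for some quadratic $\chi$ that agrees with $\chi_1$ on any prescribed finite set of places.

\begin{proposition}\label{twist}
Assume \eqref{range} and let $\Pi$ be of type $r$. Fix a large finite set $S_0$ of finite places, a character $\xi_v$ of $F_v^\times$ for each $v\in S_0$, and a finite place $w\notin S_0$. There is a quadratic character $\chi$, with prescribed component at $v_0$, such that
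\begin{enumerate}
\item $\chi$ is ramified at $w$, and $\chi_v\xi_v\neq1$ for $v\in S_0$;
\item $L^S(s,\Pi\otimes\chi\circ\nu)$ has no zero at $s_0$, where $S$ consists of $S_0$, the real places and the ramified places of $\chi$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $b_i\leq a$, all the points $s_0+j$ in \eqref{Lfact} are at least $1$, and the corresponding factors have no zero there \cite{JS}. So we may assume that there is a long block $\mu[b]$. By Lemma \ref{blocks} it is unique, $\mu$ belongs to $\GL_2$, and $F\neq\QQ$.

Since $b\geq2$, \S\ref{real} gives $\mu_v=\delta_t$ with $t\geq\frac{b-1}2$ at every real place. Hence $L(s,\mu_v\chi_v)=\Gamma_\CC(s+t)$ is finite at the points $s_0+j$. At $v\in S_0$ there are at least four quadratic characters. For at most two of them does $L(s,\mu_v\chi_v)$ have a real pole. We choose $\chi_v$ different from these and from $\xi_v^{-1}$, and we choose $\chi_w$ ramified. At a ramified place of $\chi$ outside $S_0$ the local factor is $1$.

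It is now enough that the complete function $L(s,\mu\chi)$ be nonzero at the points $s_0+j\in\frac{a+b}2+\ZZ$. By \cite{JS} and the functional equation, only the point $\frac12$ can cause trouble. It occurs only if $b\not\equiv a \pmod 2$, and then $\mu$ has trivial central character. Let $v_1\neq v_0$ be a real place. Since $\mu_{v_1}\otimes\sgn=\mu_{v_1}$, changing $\chi_{v_1}$ changes the sign in \eqref{root}. So we can arrange $\varepsilon(\mu\chi)=1$, and the theorem quoted above concludes the proof.
\end{proof}

\section{Local theta correspondence}
In this section we check that the local lifts are nonzero. At $v_0$ we also show that the Kudla--Millson vector detects them.

For $|I|=n$, let $\phi_I\in\cS(V_{v_0}^n)$ be the standard Gaussian multiplied by the minor $\det(x_{ij})_{i\in I}$ in the positive coordinates. The $\phi_I$ span a copy of $\wedge^n\CC^p\boxtimes1$.

\begin{lemma}\label{arch}
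\begin{enumerate}
\item The representation $A_r^\star$ has a nonzero lift to genus $n$, and none to a smaller genus.
\item The $\phi_I$ generate, under $\mathfrak{sp}_{2n}$, the whole $\wedge^n\CC^p\boxtimes1$-isotypic part of the Fock model.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $e_1,\dots,e_p$ be the positive basis vectors, $x=(e_{r+1},\dots,e_p)$, and $H=\OO(r,1)$ the stabilizer of $x$. On exact $r$-forms define $\lambda(d\beta)=\int_{S^{r-1}}\beta$, where $S^{r-1}$ is the sphere preserved by $H$. (Such periods are studied in \cite{KS}.) The group $H$ acts on $\lambda$ through a character of $\pi_0(H)$. Now $\lambda(dx_1\wedge\dots\wedge dx_r)\neq0$. In $A_r^\star$ this vector is $e_{r+1}\wedge\dots\wedge e_p$, which is fixed by $\OO(r)\times\OO(1)$. So $\lambda$ is $H$-invariant. The integral
\begin{equation}\label{pairing}
\int_{H\backslash \OO(p,1)}\phi(h^{-1}x)\,\lambda(hu)\,dh,\qquad \phi\in\cS(V_{v_0}^n),\ u\in A_r^\star,
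\end{equation}
converges, because the orbit of $x$ is closed and $\lambda(hu)$ has moderate growth. It is an invariant pairing, and it is nonzero for suitable $\phi$ supported near $x$. In genus $k$ only the $\OO(p)$-types whose Young diagram has at most $k$ rows occur \cite{KV}. This gives the second assertion.

(2) This is a case of an argument of Howe \cite{Ho}. By \cite{KV}, the multiplicity space is $M^+\otimes M^-$. Here $M^+$ is a lowest weight module generated by a vector $v^+$, corresponding to the minors. Likewise $M^-$ is a highest weight module generated by a vector $v^-$, corresponding to the constants. Applying lowering operators to $v^+\otimes v^-$ gives $v^+\otimes M^-$. Applying raising operators then gives everything, by induction on the degree in $M^+$.
\end{proof}

At the other real places the Gaussian similarly generates the $\OO(m)$-invariants. At a finite place we use the conservation relation \cite{SZ}: for an irreducible representation $\sigma$ of $\OO(V')$, the first genera in which $\sigma$ and $\sigma\otimes\det$ occur add up to $\dim V'$.

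\begin{lemma}\label{finite}
Let $V'$ be a quadratic space over $F_v$, with $v$ finite. Let $\sigma$ be an irreducible representation of $\OO(V')$, and let $2n'\geq\dim V'$.
\begin{enumerate}
\item One of $\sigma$ and $\sigma\otimes\det$ lifts to genus $n'$.
\item Suppose that $v$ is good for $V'$, and that $\sigma$ contains a character $\kappa\neq\det$ of $K_v$ that factors through $(\nu,\det)$. Then $\sigma$ lifts to genus $n'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate. If (2) fails, then $\sigma\otimes\det$ lifts to a genus $k$ with $2k\leq\dim V'-2$. So the nontrivial character $\kappa\det$ occurs in $\cS(V'^k)$. Given $x\in V'^k$, the lattice vectors orthogonal to $x$ reduce to a subspace of codimension at most $k$. The form on this subspace has rank at least $2$, so it represents both square classes of units. Hence $x$ is fixed by reflections in $K_v$ of both spinor norms, and $\kappa\det$ is nontrivial on one of them. A function that transforms by $\kappa\det$ therefore vanishes at every $x$, a contradiction.
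\end{proof}

\section{Global theta lifts and residual representations}
In this section we show that every representation of type $r$ has a normalized twist that lifts to genus $n$.

\subsection{Convergence}
Let $w$ be a good place. We call $\phi\in\cS(V(\AA)^n)$ \emph{adapted} if $K_w$ acts on it by $\chi_w\circ\nu$ or by $(\chi_w\circ\nu)\det$, with $\chi_w$ quadratic and ramified. The next lemma is a simple form of regularization at a finite place (cf.~\cite{Ic}).

\begin{lemma}\label{decay}
If $\phi$ is adapted, then $\theta(g,h;\phi)$ is rapidly decreasing in $h$.
\end{lemma}
\begin{proof}
We may assume that $V$ is isotropic. For every isotropic $e\in V_w$ and every $x\in(e^\perp)^n$ we have
\begin{equation}\label{radon}
\int_{\QQ_w^n}\phi_w(x+u e)\,du=0 .
\end{equation}
Indeed, we may take $e$ primitive, complete it to a hyperbolic plane in the lattice, and take $x$ orthogonal to this plane. The element $t\in\ZZ_w^\times\subset\GL_1$ lies in $K_w$ and has spinor norm $t$. It preserves the integral and also multiplies it by $\chi_w(t)$, which proves \eqref{radon}.

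On a Siegel set write $h=th_0$, with $t\geq1$ real and $h_0$ in a compact set. Poisson summation in the $e$-coordinates gives
$$\theta(g,h;\phi)=t^n\sum_{u,u'\in\QQ^n}\ \sum_{x_1\in V_1^n}\hat\phi_{g,h_0}(tu,x_1,tu').$$
The terms with $u=u'=0$ vanish by \eqref{radon}, and the rest decreases rapidly.
\end{proof}

For adapted $\phi$, the lift $\theta(\phi,\varphi)$ is thus defined for every automorphic form $\varphi$. It is continuous in $\phi_\infty$ and invariant under $G(F\otimes\RR)$.

\subsection{The cuspidal criterion}\label{gqt}
Let $\sigma$ be a cuspidal representation of $\OO(V')$, and let $\frac12\dim V'\leq n'<\dim V'$. Suppose that the lifts of $\sigma$ to smaller genera vanish. Then \cite[Theorems 1.2 and 1.3]{GQT} (see also \cite{Ya}) say that the lift to genus $n'$ is nonzero if and only if all the local lifts are nonzero and
$$L\bigl(n'+1-\tfrac12\dim V',\sigma\bigr)\neq0 .$$
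Here $L$ is the complete doubling $L$-function, and it is holomorphic at this point when the local lifts are nonzero. The local factors have no zeros. Also, a nonzero lift stays nonzero in every larger genus \cite{Ra}. So, with no assumption on smaller genera, the lift is nonzero as soon as the local lifts are nonzero and some partial $L$-function has no zero at this point.

\begin{theorem}\label{lift}
Assume \eqref{range} and let $\Pi$ be of type $r$. After twisting by a sign character, $\Pi$ is normalized, and $\theta(\phi,\varphi)\neq0$ for some adapted $\phi\in\cS(V(\AA)^n)$ and some coefficient $\varphi$ of a form in $\cH[\Pi]$.
\end{theorem}
\begin{proof}
\emph{Step 1: a cuspidal representation.} If $\Pi$ is cuspidal, let $\varphi$ be any nonzero coefficient, and put $(V',n',\sigma,\xi)=(V,n,\Pi,1)$.

Otherwise $F=\QQ$ and $a\geq2$. Choose $\varphi$ so that its constant term $\varphi_P$ has nonzero restriction $\varphi_1$ to $\OO(V_1)(\AA)$. By \eqref{const}, $\GL_1$ acts on $\varphi_P$ through characters $\xi|\cdot|^r$ with $\xi$ of finite order. Comparing Satake parameters shows that $\xi[b]$ is a block for some $b\geq a$. By \S\ref{real}, at most one block with $b\geq 2$ is a character. So $\xi$ is unique and quadratic. Let $\sigma$ be an irreducible subrepresentation of the module generated by $\varphi_1$, and put $(V',n')=(V_1,n-1)$.

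In both cases $\sigma$ is cuspidal, $\frac12\dim V'\leq n'<\dim V'$, and $n'+1-\frac12\dim V'=s_0$.

\emph{Step 2: the twist.} Take $S_0$ so large that outside it the places are good and all our data, including $\varphi$, are unramified. Normalizing $\Pi$ prescribes $\chi_{v_0}$ and the real places in $T$. It does not prescribe $\chi_v$ at the definite places, where $\nu$ is positive. Choose $w$, $\chi$ and $S$ by Proposition \ref{twist}.

For each finite $v\in S$ other than $w$, use Lemma \ref{finite}(1) to decide whether $v\in T$, so that the twist of $\sigma_v$ lifts to genus $n'$. Put no place outside $S$ in $T$. At those places the twist is spherical, so it lifts by Lemma \ref{finite}(2). At $w$ both choices lift, again by Lemma \ref{finite}(2), and we use this freedom to make $|T|$ even. From now on $\Pi,\varphi,\sigma,\xi$ denote the twisted objects.

If $\Pi$ is cuspidal, its lift is nonzero by Lemma \ref{arch}(1) and \S\ref{gqt}. Since $\Pi$ is irreducible, $\theta(\phi,\varphi)\neq0$ for some $\phi$. As $\varphi$ is an eigenvector of $K_w$, averaging over $K_w$ makes $\phi$ adapted. This proves the theorem for cuspidal $\Pi$.

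\emph{Step 3: the lift of the constant term.} Now let $\Pi$ be residual, and let $e_p$ be the positive basis vector in the plane of $e$ and $e'$. By \eqref{const}, only the $\varphi_I$ with $p\in I$ have a nonzero constant term on the Levi factor. They correspond to $\wedge^{n-1}\CC^{p-1}\wedge e_p$, on which $-1\in\GL_1(\RR)$ acts by $-1$. So $\xi$ is odd, and $\sigma_\infty=\wedge^{n-1}\CC^{p-1}$, which lifts to genus $n-1$ by \cite{KV}. Since $\xi_v\neq1$ for all $v\in S$, we have
\begin{equation}\label{L0}
L^S(0,\xi)\neq0 .
\end{equation}
Moreover $L^S(s,\Pi)=L^S(s,\sigma)L^S(s+\frac{a-1}2,\xi)L^S(s-\frac{a-1}2,\xi)$, and the last two factors are entire. Hence $L^S(s,\sigma)$ has no zero at $s_0$. By \S\ref{gqt}, $\sigma$ lifts to genus $n-1$.

For $v\notin S$, the Schwartz functions invariant under the stabilizer of the lattice of $V_1$ are spanned by the metaplectic translates of the standard one (Howe; see \cite[Chapter 5]{MVW}). So
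\begin{equation}\label{small}
\theta(\phi_1,\varphi_1)(g')\neq0
\end{equation}
for some factorizable $\phi_1\in\cS(V_1(\AA)^{n-1})$ that is standard outside $S$, and some $g'\in\Mp_{2n-2}(\AA)$ that is trivial at $S$.

\emph{Step 4: the lift of $\Pi$.} Write elements of $V^n$ as $(x',x_n)$. Let $\phi$ be adapted and standard outside $S$, with $\phi_v$ vanishing near $x_n=0$ for $v\in S$. As in \cite{Ra}, we take the constant term along the parabolic subgroup of $\Mp_{2n}$ with Levi factor $\GL_1\times\Mp_{2n-2}$. This keeps the terms in which $x_n$ is isotropic and orthogonal to $x'$, and it integrates over the translations $x'\mapsto x'+ux_n$. Put
$$\tilde\phi_h(x_1,t)=\int_{\AA^{n-1}}\omega(g',h)\phi\,(x_1+ue,\,te)\,du .$$
The constant term of $\theta(\cdot,h;\phi)$ at $g'$ is then
$$\sum_{\gamma\in P(\QQ)\backslash G(\QQ)}\Psi(\gamma h),\qquad \Psi(h)=\sum_{x_1\in V_1^{n-1}}\ \sum_{c\in\QQ^\times}\tilde\phi_h(x_1,c).$$
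The function $\Psi$ is left invariant under the adelic unipotent radical of $P$, and $\tilde\phi_{th}(x_1,c)=|t|^{n-1}\tilde\phi_h(x_1,t^{-1}c)$. We have $\tilde\phi_h(x_1,0)=0$ by assumption, and $\int\tilde\phi_h(x_1,t)\,dt=0$ by \eqref{radon}. So $\Psi(th)$ decreases rapidly as $|t|\to0$ and as $|t|\to\infty$, and we may unfold against $\varphi$.

The modulus character of $P$ is $|t|^{m-2}$, and $(n-1)+r-(m-2)=0$. The integral over $\GL_1$ is therefore a Tate integral at $s=0$. Up to a nonzero constant, the constant term of $\theta(\phi,\varphi)$ at $g'$ equals
\begin{equation}\label{klingen}
L^S(0,\xi)\int_{P(\QQ_S)\backslash G(\QQ_S)}\theta\bigl(\phi^\flat_h,\varphi_P(\,\cdot\,h)\bigr)(1)\,dh,
\end{equation}
where $\phi^\flat_h(x_1)=\int_{\QQ_S^\times}\tilde\phi_h(x_1,t)\xi(t)\,d^\times t$ and the inner lift is that of $\OO(V_1)$.

Expression \eqref{klingen} also makes sense when $\phi$ is not adapted, and the averaging over $K_w$ does not change it. So we may choose $\phi_S$ freely. For $v\in S$, the pairs $(x',x_n)$ with $x_n\neq0$ isotropic and $x'\perp x_n$ form a submanifold of $V_v^n$ that fibres over $P(\QQ_v)\backslash G(\QQ_v)$. Every test function on it extends to a $\phi_v$ vanishing near $x_n=0$. We may therefore take $\phi_h^\flat$ concentrated near the identity coset, where it is a bump function times a function arbitrarily close to $\omega(g')\phi_1$. Then \eqref{klingen} is nonzero by \eqref{L0} and \eqref{small}.
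\end{proof}

\section{Special cycles on hyperbolic manifolds}
In this section we pass from theta lifts to periods and prove the main theorem.

\subsection{The form of Kudla--Millson}
For $x\in V^n$ define $u_x:D\to\RR^n$ by $u_x(z)=((x_j,z))_j$. In signature $(p,1)$ the form of \cite{KM} is, up to a constant,
$$\varphi_{KM}(x)=\sum_I\phi_I(x)\,\omega_I=e^{-\pi\operatorname{tr}(x,x)}\,u_x^*\bigl(e^{-2\pi|u|^2}du_1\wedge\dots\wedge du_n\bigr).$$
It has weight $m/2$, and the lowering operators of $\mathfrak{sp}_{2n}$ send it to differentials of Schwartz forms \cite{KM}. We need the Thom property of $\varphi_{KM}$ against forms that do not decay (cf.~\cite{FM}). Let $Y_t$ be $Y$ with its cusps cut off at height $y=t$.

\begin{lemma}\label{thom}
Let $c$ be a bounded $\Gamma$-invariant function on a lattice in $V^n$, supported on the tuples with a fixed totally positive definite Gram matrix. Let $\gamma$ be a centered Gaussian $n$-form on $\RR^n$ of mass one. For a square integrable harmonic $r$-form $\alpha$ on $Y$ we have
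$$\lim_{t\to\infty}\int_{Y_t}\sum_xc(x)\,u_x^*\gamma\wedge\alpha=\sum_{x\bmod\Gamma}\pm\, c(x)\int_{Z_{\langle x\rangle}}\alpha .$$
\end{lemma}
\begin{proof}
Radial integration gives an integrable $(n-1)$-form $\beta$ on $\RR^n$, with Gaussian decay, such that $d\beta=\gamma-\delta_0$ and $(-1)^*\beta=(-1)^n\beta$. Each $u_x$ is a submersion with zero fibre $D_{\langle x\rangle}$. By Stokes' theorem we must show that $\int_{\partial Y_t}\sum c(x)u_x^*\beta\wedge\alpha$ tends to $0$.

Use the coordinates \eqref{coord} at a cusp. If $x$ is not orthogonal to $e$, then $|u_x|\gg t$ on the horosphere, so these $x$ contribute a rapidly decreasing amount. The $x$ orthogonal to $e$ form finitely many orbits under the translation lattice $\Lambda$ of the cusp. For such an $x$ we have $u_x=A(\zeta-\zeta_0)/t$, with $A$ a surjective rational linear map. Its orbit contributes
$$\int_{(\Lambda\cap\ker A)\backslash\RR^{p-1}}u_x^*\beta\wedge\alpha .$$
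Since $\int|u_x^*\beta|=O(t)$, \eqref{const} lets us replace $\alpha$ by $\alpha_0$. The point reflection about $\zeta_0$ then multiplies the integral by $(-1)^{n+r+p-1}=-1$. So the integral is zero.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\cN\subset\cH$ consist of the forms whose periods vanish over all $r$-dimensional special cycles in all components. By duality it suffices to prove that $\cN=0$. The space $\cN$ is stable under $K_\infty\times G(\AA_f)$ and under multiplication by sign characters. If it is nonzero, it therefore contains $\cH[\Pi]$ for some $\Pi$ that satisfies the conclusion of Theorem \ref{lift}.

So $\theta(\phi,\varphi_J)\neq0$ for an adapted $\phi$ and a coefficient $\varphi_J$ of some $\alpha\in\cN$. By continuity we may take $\phi=\phi_\infty\otimes\phi_f$, with $\phi_\infty$ in the Fock model and of the same $K_\infty$-type as $\varphi_J$. The lift commutes with $\mathfrak{sp}_{2n}$. By Lemma \ref{arch}(2) we may thus take $\phi_\infty$ to be some $\phi_I$, tensored with Gaussians at the definite places. By Schur's lemma,
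$$\Theta=\sum_I\theta(\phi_I\otimes\phi_f,\varphi_I)=\int_{X_K}\theta(\,\cdot\,;\varphi_{KM}\otimes\phi_f)\wedge\alpha$$
is nonzero.

Since $\alpha$ is closed, Lemma \ref{decay} and Stokes' theorem show that the lowering operators kill $\Theta$. After translating $\phi_f$ by $\Mp_{2n}(\AA_f)$, we obtain a nonzero holomorphic Siegel modular form over $F$ of genus $n\geq2$ and weight $m/2$. Its Fourier coefficients are supported on semidefinite matrices.

Some definite coefficient is nonzero. If $V$ is anisotropic, this is because a tuple with singular Gram matrix is linearly dependent, so that $\varphi_{KM}(x)=0$. If $F=\QQ$, it is because a nonzero singular modular form has weight less than $n/2$ \cite{Fr}. On the other hand, Lemma \ref{thom} shows that every definite coefficient is a finite combination of periods of $\alpha$. These are all zero, a contradiction. \qed

\subsection{Proof of Theorem \ref{closed} and Corollary \ref{cor}}
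If $Y$ is closed and $F=\QQ$, then $p=3$ by Meyer's theorem, and $r=1$. So \eqref{range} always holds. The special cycles are rational classes that span over $\CC$, hence they span over $\QQ$. For the corollary, note that $Z_U\to Y$ factors through $Z_{U'}$ for every $U'\subset U$. \qed

\section{Classes that are not detected by special cycles}
In this section we prove the two negative results. Both start from the following lemma, in which $q$ is arbitrary. Let $W=U^\perp$ and $H=\OO(W)$, and take the base point of $D$ on $D_U$. Let $X_H\to X_K$ be the analogue of $X_K$ for $H$, with its $H(\AA)$-invariant orientation.

\begin{lemma}\label{components}
Suppose that $W$ is indefinite at $v_0$ and that $\dim W\geq3$. Let $\eta$ be a compactly supported form on $X_K$ with nonzero integral over one component of $X_H$. Then, after shrinking $K$, we have $\int_{X_H}\epsilon\eta\neq0$ for some sign character $\epsilon$.
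\end{lemma}
\begin{proof}
By strong approximation for $\mathrm{Spin}(W)$, the set $\pi_0(X_H)$ is a finite abelian quotient of $H(\AA)$ that factors through $(\nu,\det)$. The spinor norms of $\SO(W)$, rational or adelic, are exactly the elements that are positive at the definite places. Hence every character of $\pi_0(X_H)$ is the restriction of a sign character. Now apply Fourier inversion.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Put $b=a+1$. The hypothesis on $r$ says that $r\geq2b$.

\emph{Step 1: the parameter.} Put $t_1=a+\frac12$ and $t_2=t_1+b$. Let $t_3,\dots,t_l$ be the numbers $s_0+2b,\dots,s_0+r-1$, if there are any. Choose a CM extension $E/F$ that splits at every finite place where $\SO(V)$ is not quasi-split. We shall choose Hecke characters $\lambda_i$ of $E$ with
$$\lambda_i|_{\AA^\times}=\omega_{E/F}^{2t_i},\qquad \lambda_{i,v}(z)=(z/|z|)^{2t_i}\quad(v\text{ real}).$$
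Let $\mu_i$ be the cuspidal representation of $\GL_2$ induced from $\lambda_i$, and set
$$\psi=\mu_1[b]\boxplus\mu_2[b]\boxplus\mu_3[1]\boxplus\dots\boxplus\mu_l[1]\boxplus1[a]\ \bigl(\boxplus\,\eta[1]\bigr).$$
The quadratic character $\eta$ is present only for even $m$, and it is chosen so that $\det\psi$ is the discriminant character of $V$. It is nontrivial, because its signs at $v_0$ and at the other real places differ. Then $\psi$ is a parameter for $\SO(V)$ with the infinitesimal character of the trivial representation.

Fix a finite place $w$ inert in $E$, with $\eta_w\neq1$ if $m$ is even. The product of the groups $E_v^1$ over all the nonsplit places is compact, and it embeds in $E^1\backslash\AA_E^1$. So the nonsplit components of $\lambda_i$ can be changed at finitely many places without changing them at the others. We require that
\begin{itemize}
\item $\lambda_{1,v}=\lambda_{2,v}$ at each nonsplit finite place $v\neq w$;
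\item the $\mu_{i,w}$ are distinct and supercuspidal;
\item $\varepsilon(\mu_{1,w}\chi_w)=\varepsilon(\mu_{2,w}\chi_w)$ for all quadratic $\chi_w$.
\end{itemize}
The last condition can be met because there are infinitely many candidates and finitely many patterns of signs.

At every place, $\varepsilon(\mu_{1,v}\chi_v)\varepsilon(\mu_{2,v}\chi_v)$ is now independent of the quadratic character $\chi_v$. At split places this holds because both are principal series, and at real places because both are discrete series. By \eqref{root}, $\varepsilon(\mu_1\chi)\varepsilon(\mu_2\chi)$ is independent of $\chi$. If it equals $1$, twist $\mu_2$ by a quadratic character that is odd at exactly one real place and trivial at the ramified finite places of $\mu_1$ and $\mu_2$. By \eqref{root} the product becomes $-1$. Hence we may assume that
\begin{equation}\label{vanish}
L(\tfrac12,\mu_1\chi)L(\tfrac12,\mu_2\chi)=0\quad\text{for every quadratic }\chi .
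\end{equation}

\emph{Step 2: the parameter occurs.} We claim that $\Theta_{\psi_v,1}\neq0$ for all $v$. At real places this is \S\ref{real}. At quasi-split finite places it holds because the twisted transfer is a nonzero twisted character \cite[Theorem 2.2.1]{Ar}. At the remaining places every $\mu_{i,v}$ is a principal series. Since the Witt index is at least $r$, $\psi_v$ is then the parameter of a character of a Levi subgroup of $\SO(V_v)$. Transfer commutes with induction, so $\Theta_{\psi_v,1}$ is a nonzero multiple of the induced character. This proves the claim.

At $w$ the blocks remain irreducible and distinct, so $\cS_{\psi_w}=\cS_\psi$. Exchanging the two factors $\mathrm{SL}_2$ turns $\psi_w$ into a discrete tempered parameter. Up to sign, the $\Theta_{\psi_w,s}$ are the Aubert duals of the distributions attached to that parameter (see \cite[\S7.1]{Ar} and \cite{AGIKMS}). They are therefore linearly independent. Choose $f_w$ so that only $s=1$ survives in \eqref{trace}. The trace is then nonzero for suitable $f$. By \S\ref{real}, we obtain a representation $\Pi$ of $G$ of type $r$ with parameter $\psi$.

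\emph{Step 3: its periods vanish.} Suppose that some $\alpha\in\cH[\Pi]$ has a nonzero period over a special cycle. By Lemma \ref{components}, a twist $\Pi'$ of $\Pi$, with parameter $\psi\chi$, has a nonzero period over $[H]$. This period is nonzero on the coefficient along $D_U$, so $K_\infty\cap H$ fixes that coefficient. Hence $\Pi'$ is normalized.

Let $x$ be a basis of $U$. The Fourier coefficient of $\theta(\phi,\varphi)$ at the Gram matrix of $x$ is the adelic version of \eqref{pairing}, with $\lambda$ the period over $[H]$. So $\Pi'$ has a nonzero lift to genus $n$. By Lemma \ref{arch}(1) this is its first occurrence. The lift is thus cuspidal, and $L(s_0,\Pi')\neq0$ by \S\ref{gqt}.

The parameter of the lift is a quadratic twist of $\psi\chi\boxplus1[a]$. Parameters of the discrete spectrum have no repeated block, by \cite{Ar} for symplectic groups and \cite[Theorem 1.1]{GI} for metaplectic groups. So $1[a]$ is not a block of $\psi\chi$, and all the factors of \eqref{Lfact} are holomorphic at $s_0$. Since $s_0+\frac{1-b}2=\frac12$, \eqref{vanish} gives $L^S(s_0,\Pi')=0$. The $\mu_i$ are tempered, so the Langlands exponents of each $\Pi'_v$ are at most $\frac{b-1}2<s_0$. The local doubling factors are therefore holomorphic at $s_0$ \cite{Ya}. Hence $L(s_0,\Pi')=0$, a contradiction.

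So a nonzero form in $\cH[\Pi]$ gives, on some component $Y$, a nonzero class that vanishes on every special cycle. \qed

\subsection{Proof of Theorem \ref{oddq}}\label{pfodd}
Suppose that a compactly supported closed form has nonzero integral over $Z_U$. By Lemma \ref{components}, there is such a form $\eta$ with $\int_{X_H}\eta\neq0$. Let $x$ be a basis of $U$, and let $\phi_f$ be the characteristic function of $Kx$. By \cite[Theorem 2]{KM},
$$f=\int_{X_K}\theta(\,\cdot\,;\varphi_{KM}\otimes\phi_f)\wedge\eta$$
is a holomorphic Siegel modular form of genus $n$ and weight $m/2$. Its coefficient at the Gram matrix of $x$ is a nonzero multiple of $\int_{X_H}\eta$. (Here $\phi_f$ is extended from the tuples with this Gram matrix to a $K$-invariant Schwartz function.) The singular coefficients of $f$ and of its translates involve the Euler form, which is zero for odd $q$. So $f$ is a nonzero cusp form.

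Since $\langle f,f\rangle\neq0$, the theta kernel is not orthogonal to $f$. The irreducible lowest weight module $\tau$ generated by $f$ at $v_0$ is therefore a quotient of the Weil representation for $\OO(p,q)$. The $\mathrm U(n)$-types of $\tau$ have highest weights $(\frac m2+k_1,\dots,\frac m2+k_n)$ with $k_i\geq0$. Since $\frac m2-\frac{p-q}2=q$, such a type has degree $nq+\sum k_i$ in the Fock model. The lowest type thus has minimal degree, so it occurs in the joint harmonics \cite{Ho}.

By \cite{KV}, the rectangle with $n$ rows of length $q$ is then the Young diagram of a representation of $\OO(p)$. The first two columns of such a diagram contain at most $p$ boxes. As $q\geq2$ this gives $2n\leq p$, contrary to the hypothesis. \qed

\end{document}
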